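\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Var}{\operatorname{Var}}

\title{On the Limit Distribution of Empirical Transport Costs\\ in Dimensions Four and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit distribution of the one-sample empirical optimal transport cost, centered at its population value, in every dimension $d\geq 4$. The two distributions are arbitrary apart from having compact support, and the class of costs includes $|x-y|^{r}$ for all $r\geq 2$. The limit has two components. The ``variance'' term is the supremum of a Gaussian process over the optimal potentials. The ``bias'' term is a dimensional constant times an explicit integral involving the Hessian of a potential. For $d\geq 5$ only the bias survives, at rate $n^{2/d}$. For $d=4$ the rate is $\sqrt n$ and the limit is the sum of the two terms. As an application, a half-sample correction yields valid root-$n$ confidence intervals in dimension four when the potential is unique, with no smoothness conditions on the distributions.
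\end{abstract}

\section{Introduction}

Optimal transport costs are now a routine way of comparing distributions in statistics, econometrics and machine learning.\footnote{See \cite{survey} for a review of the applications and of the limit theory.} The cost $\T(P,Q)$ between an unknown distribution $P$ on $\mathbb{R}^{d}$ and a reference distribution $Q$ is usually estimated by $\T(P_n,Q)$, where $P_n$ is the empirical distribution of a sample. Inference then requires the limit distribution of the error $\T(P_n,Q)-\T(P,Q)$.

For smooth costs this limit is known when $d\leq 3$. In higher dimensions the general central limit theorems are centered at $E[\T(P_n,Q)]$, which is not the quantity of interest. The difference between the two centerings has been bounded, but its limit has been identified only when $P=Q$, or in cases that reduce to this one. Dimension four is the most delicate. There the bias is comparable to the standard deviation, and the general published bounds, of order $n^{-1/2}\log n$, do not even give tightness at rate $\sqrt n$.

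This paper determines the limit for all $d\geq 4$ and all compactly supported $P$ and $Q$. We prove the second and third lines of the following display; the first is due to \cite{HKMS}.
\begin{align*}
\sqrt n\,\{\T(P_n,Q)-\T(P,Q)\}&\Rightarrow V &&\text{if } d\leq 3,\\
\sqrt n\,\{\T(P_n,Q)-\T(P,Q)\}&\Rightarrow V+B &&\text{if } d=4,\\
n^{2/d}\{\T(P_n,Q)-\T(P,Q)\}&\rightarrow B &&\text{if } d\geq 5.
\end{align*}
Here $V$ is the supremum of a Gaussian process over the set of optimal potentials, and $B$ is the constant in (\ref{eq:B}) below. The distributions may have atoms, singular parts or disconnected supports. Neither the optimal plan nor the potential has to be unique, and no regularity of a transport map is assumed.

The two terms arise at opposite scales. The term $V$ comes from the random masses of regions of fixed size, and $B$ comes from the positions of observations at mutual distance of order $n^{-1/d}$. Between these lie of order $\log n$ dyadic scales. When $d=4$, the usual chaining argument charges $n^{-1/2}$ to each of them, whereas a limit theorem needs their \emph{total} contribution to be $o(n^{-1/2})$.

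Our proof of this shares a feature with Pouzo's analysis of regularized M-estimators \cite{Pouzo}. The links of a chain need not be measured in one norm. Each level can have its own norm and truncation threshold, chosen by balancing two errors at the given sample size. In \cite{Pouzo} this device accommodates slowly mixing data. Here a similar one appears in the dual transport problem, which is an M-estimation problem with a set-identified parameter.

Finally, we use the form of the limit to remove the bias. Comparing the estimator with its two half-sample versions gives a consistent estimator of $B$ that involves no tuning parameter.

\medskip

\textbf{Related Literature.} First, our results belong to the limit theory for empirical transport costs. Limits centered at the population value were obtained in \cite{SM} for finite spaces and in \cite{HKMS} under a Donsker condition, which holds for smooth costs when $d\leq 3$. Under smoothness conditions, see \cite{MBNW,Kono}; the former also treats higher dimensions, using density estimators in place of $P_n$. Limits centered at the expectation hold in every dimension \cite{dBL,dBGL}. Rates of convergence for smooth costs are given in \cite{Chizat,MNW,HSM,KW}.

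Second, we rely on work on random matching. For $P=Q$, upper and lower limits of the expected cost were derived in \cite{BB,DSS,GT}. Huesmann, Goldman and Trevisan \cite{HGT} proved that the two limits agree for the quadratic cost; see also \cite{HW}. Their theorem is the closest to ours. It covers every compactly supported $P=Q$ if $d\geq5$. If $d=4$, it requires a H\"older density bounded away from zero on a regular connected domain. We use only its uniform case. For distinct smooth distributions in the plane, the mean cost is expanded in \cite{Xu}. Fluctuations around the mean for the uniform law on the torus are studied in \cite{FM}. To our knowledge, no earlier result gives the limit for general $P\neq Q$ in any dimension $d\geq4$.

Third, several devices in the proofs are borrowed or have precedents. Level-dependent norms also appear in \cite{Pouzo,Pouzo2}, although we invoke no theorem of those papers. Stopping a chain when a bracket becomes too wide goes back to \cite{Ossiander}. Our coordinates on the optimal plan are a version of Minty's parametrization \cite{Minty,AA}, used for general costs in \cite{MPW}. Boundary functionals and Poisson approximation on small cubes are used as in \cite{BB}. The half-sample correction is Quenouille's \cite{Quenouille}; \cite{KSW} use it for a similar purpose in frontier estimation.

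\medskip

\textbf{Roadmap.} Section \ref{sec:ex} works out three examples, and Section \ref{sec:model} sets up the problem. Section \ref{sec:main} states the limit theorem and the chaining inequality behind it. Section \ref{sec:corr} treats bias correction. The Appendix contains the proofs.

\medskip

\textbf{Notation.} Lebesgue measure is written $\lambda$ or $|\cdot|$, and ``a.e.'' and ``null'' refer to it. The \emph{density} of a measure means the density of its absolutely continuous part. We write $\alpha f=\int f\,d\alpha$, $\|\alpha\|$ for the total variation norm, and $A[v]=v^{T}Av$. For measures $\alpha,\beta$ of equal mass, $\T_g(\alpha,\beta)$ is the infimum of $\int g\,d\pi$ over their couplings $\pi$. It is written $\T_A$ if $g(z,z')=A[z-z']$, and $W_2^2$ if $A=I$. Let $U=[0,1)^d$, and let $\D_j$ be its partition into half-open dyadic cubes of \emph{level} $j$, with side $\ell(R)=2^{-j}$. The constant $C$ may change between lines. It is universal in Theorem \ref{thm:chain} and its proof, and may depend on $(d,c,P,Q)$ elsewhere.

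\section{Illustrative Examples}\label{sec:ex}

The statements in this section follow from Theorem \ref{thm:main} and are verified in Appendix \ref{app:rest}. The first example shows that the bias is present whenever both distributions are absolutely continuous.

\begin{example}[Two densities]\label{ex:dens}
Let $c(x,y)=|x-y|^2$. Let $P$ and $Q$ be absolutely continuous with compactly supported densities $p$ and $q$, and let $T$ be the optimal map. Then
\begin{align}\label{eq:Bquad}
B=\kappa_d\int \{p(x)\,q(T(x))\}^{-1/d}\,P(dx)\in(0,\infty),
\end{align}
where $\kappa_d$ depends only on $d$. For uniform distributions on bounded sets $\Omega$ and $\Omega'$, this equals $\kappa_d(|\Omega||\Omega'|)^{1/d}$, whatever the shapes of the sets. If $d=4$ and the support of $P$ is the closure of a connected open set, the potential $f_0$ is unique on that support and
\[
\sqrt n\,\{W_2^2(P_n,Q)-W_2^2(P,Q)\}\Rightarrow N(B,\Var_P f_0).
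\]
Thus the usual Wald interval has the wrong asymptotic coverage. $\triangle$
\end{example}

\begin{example}[A disconnected support]\label{ex:two}
Let $P=Q$ be uniform on the union of two unit cubes of $\mathbb{R}^4$ at distance $s>0$. Then
\[
\sqrt n\,W_2^2(P_n,P)\Rightarrow \sqrt2\,\kappa_4+\tfrac12 s^2\,|N(0,1)|.
\]
The first term is the cost of matching within the cubes. The second is the cost of carrying the surplus of one cube across the gap. $\triangle$
\end{example}

\begin{example}[Singular distributions]\label{ex:sing}
If either $P$ or $Q$ is singular with respect to Lebesgue measure, then $B=0$, even if both supports have non-empty interior. For $d=4$ the limit then has the same form as for $d\leq3$. For $d\geq5$ the error is $o_P(n^{-2/d})$. $\triangle$
\end{example}

\section{The Model and the Estimator}\label{sec:model}

\subsection{The Data and the Cost}

Let $P$ and $Q$ be probabilities on $\mathbb{R}^d$ with compact supports $\mathbb{X}$ and $\mathbb{Y}$. We observe $X_1,\dots,X_n$, i.i.d.\ with law $P$. We write $\T=\T_c$ for a cost $c$ that satisfies the following standing condition.

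\begin{assumption}\label{ass:c}
The function $c:\mathbb{R}^d\times\mathbb{R}^d\to\mathbb{R}$ is twice continuously differentiable. For each $x$ the map $y\mapsto\nabla_xc(x,y)$ is injective, and for each $y$ the map $x\mapsto\nabla_yc(x,y)$ is injective.
\end{assumption}

This is the usual twist condition. It holds for $c(x,y)=h(x-y)$ with $h$ strictly convex and $C^2$, and in particular for $|x-y|^r$ with $r\geq2$.

\subsection{The Dual Problem}

Fix a closed ball $\mathbb{K}$ whose interior contains $\mathbb{X}\cup\mathbb{Y}$. The \emph{parameter set} $\mathcal{F}$ consists of the functions on $\mathbb{K}$ of the form $f(x)=\min_{y\in\mathbb{Y}}\{c(x,y)-g(y)\}$, with $g$ continuous, that satisfy $Pf=0$. Put $f^c(y)=\min_{x\in\mathbb{K}}\{c(x,y)-f(x)\}$ for $y\in\mathbb{K}$. One can always take $g=f^c$, so $\mathcal{F}$ is closed. It is also bounded and equi-Lipschitz, hence compact in the uniform norm. Kantorovich duality (\cite{Villani}, Theorem 5.10) gives
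\[
\T(P',Q)=\max_{f\in\mathcal{F}}\{P'f+Qf^c\}\qquad\text{for every probability $P'$ on }\mathbb{X}.
\]
The estimator $\T_n\equiv\T(P_n,Q)$ is therefore the optimal value of an M-estimation problem. The \emph{identified set} $\cS$ is the set of maximizers at $P'=P$. We fix a dense sequence $f_0,f_1,\dots$ in $\cS$. We say that \emph{the potential is unique} if all elements of $\cS$ agree on $\mathbb{X}$.

\section{Main results}\label{sec:main}

We define the two terms of the limit and state the theorem. We then introduce the measure of complexity that controls the intermediate scales.

\medskip

\textbf{The Bias Term.} Let $\xi_n$ be the empirical distribution of $n$ independent points with the uniform law $\xi$ on $U$. For $d\geq3$ the limit $\kappa_d=\lim_n n^{2/d}E[W_2^2(\xi_n,\xi)]$ exists in $(0,\infty)$; see Theorem \ref{thm:HGT}.

Take any $f\in\cS$. It is semiconcave, hence twice differentiable a.e.\ by Alexandrov's theorem. At each such $x\in\mathbb{X}$ there is a unique $T(x)\in\mathbb{Y}$ with $\nabla_xc(x,T(x))=\nabla f(x)$. The matrix $H(x)=\nabla^2_{xx}c(x,T(x))-\nabla^2f(x)$ is positive semidefinite. With $p$ the density of $P$, let
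\begin{align}\label{eq:B}
B=\frac{\kappa_d}{2}\int_{\mathbb{X}}p(x)^{1-2/d}\,\{\det H(x)\}^{1/d}\,dx.
\end{align}
Lemma \ref{lem:lift} shows that $B$ is finite and does not depend on the choice of $f$.

\medskip

\textbf{The Variance Term.} Let $\G$ be a centered Gaussian process with $E[\G f\,\G f']=\operatorname{Cov}_P(f,f')$, and let $V=\sup_i\G f_i$.\footnote{The process is continuous in probability on $\cS$, so any other dense sequence gives the same variable almost surely.}

\medskip

\textbf{Limit result.} The following theorem is the main result of the paper.

\begin{theorem}\label{thm:main}
Let $P$ and $Q$ be compactly supported and let Assumption \ref{ass:c} hold.
\begin{enumerate}
\item If $d\geq5$, then $n^{2/d}\{\T_n-\T(P,Q)\}\to B$ in $L^1$.
\item If $d=4$, then $E|V|<\infty$ and
\[
\sqrt n\,\{\T_n-\T(P,Q)\}\Rightarrow V+B,
\]
with convergence of expectations.
\item If $d=4$ and the potential is unique, then $\sqrt n\,\{\T_n-\T(P,Q)-(P_n-P)f_0\}\to B$ in $L^1$.
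\end{enumerate}
\end{theorem}

\begin{proof}
See Appendix \ref{app:main}.
\end{proof}

\begin{remark}
The theorem concerns a fixed pair $(P,Q)$ and gives no rate for the remainder. We do not treat unbounded supports or the case where $Q$ is also sampled. No closed form for $\kappa_d$ is known to us, but the procedure of Section \ref{sec:corr} does not need its value. $\triangle$
\end{remark}

\textbf{Measure of Complexity.} Let $\zeta$ be a probability on $U$, and let $\zeta_n$ be the empirical distribution of $n$ independent draws from it. For $J\geq0$ put
\[
\zeta_n^J=\sum_{R\in\D_J,\ \zeta(R)>0}\zeta_n(R)\,\zeta(\cdot\mid R).
\]
This measure keeps the sampling noise down to level $J$ and discards the rest. In particular $\zeta_n^0=\zeta$. Let $\theta(R)=\zeta(R)/|R|$.

Now take $d=4$. For a cube $R$ of level $j$, let $R^J$ be the cube of level $\min\{j,J\}$ that contains it. With the convention $0/0=0$, define
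\[
\sigma(R)=\sqrt{\theta(R)\frac{\zeta(R)}{\zeta(R^J)}},\qquad
w(R)=\max_{R'\supseteq R}\sigma(R')\sqrt{\frac{\ell(R)}{\ell(R')}},\qquad
t(R)=\frac{w(R)\ell(R)^2}{\sqrt n},
\]
where the maximum is over dyadic cubes. Informally, $t(R)$ bounds the mass that has to be routed through $R$ to correct the noise at coarser levels.

\begin{definition}[Complexity Measure]\label{def:gamma}
Let $\cL$ be the partition of $U$ into the maximal dyadic cubes $S$ that satisfy $\zeta(S)\leq t(S)$ or have level $n$. The complexity of $\zeta$ given $(n,J)$ is
\[
\gamma_{n,J}(\zeta)=\sum_{S\in\cL}w(S)|S|.
\]
\end{definition}

\begin{theorem}\label{thm:chain}
Let $d=4$. For every probability $\zeta$ on $U$, $n\geq1$ and $J\geq0$,
\[
\sqrt n\,E[W_2^2(\zeta_n^J,\zeta)]\leq C\{\gamma_{n,J}(\zeta)+n^{-1}\}.
\]
\end{theorem}

\begin{proof}
See Appendix \ref{app:chain}.
\end{proof}

\subsection{Discussion of Theorems \ref{thm:main} and \ref{thm:chain}}

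\subsubsection{Heuristics}

We first parametrize an optimal plan by a single variable $z\in\mathbb{R}^d$, with law $\zeta$. For each $f\in\cS$ this gives an exact decomposition
\[
\T_n-\T(P,Q)=(P_n-P)f+\T_{c_f}(\zeta_n,\zeta).
\]
The new cost $c_f$ lies between $0$ and $C|z-z'|^2$, and near almost every point it is close to a quadratic form. These properties hold however irregular the plan is.

Next we pass from $\zeta_n$ to $\zeta$ through $\zeta_n^J$ and $\zeta_n^K$. Here $K$ is large and fixed, and a typical cube of level $J$ holds a large but bounded number of observations. The first passage is a sum of Poisson matching problems and produces $B$. The last involves a finite-dimensional multinomial vector and produces $V$. The middle passage is negligible. This is elementary for $d\geq5$, and it follows from Theorem \ref{thm:chain} for $d=4$.

\subsubsection{On the family of norms}

The classical dyadic bound charges $\ell(R)^2$ to the link of the chain at a cube $R$. This amounts to using the uniform norm at every level. We instead measure that link by a rescaled total variation seminorm on $R$, which is at most
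\[
C\,\ell(R)^2\sum_{S\subset R}\frac{|S|}{|R|}\,\frac{\ell(S)}{\ell(R)},
\]
the sum being over the cubes at which the chain stops. Levels far above the stopping level thus receive geometrically small weight. The stopping rule $\zeta(S)\leq t(S)$ balances the cost of giving up on $S$ against the noise passing through it. It plays the role that the choice of block length at each level plays in \cite{Pouzo}.

\subsection{Upper Bounds for the Measure of Complexity}

For $k\geq1$, let $E_k(\zeta)$ be the set of $z\in U$ such that $1/k\leq\theta(R)\leq k$ for every dyadic $R\ni z$. By Lebesgue's differentiation theorem these sets increase, up to a null set, to the set where the density of $\zeta$ is positive.

\begin{proposition}\label{pro:gamma}
Let $d=4$. For all $\zeta$, $n$, $J$ and $k\geq1$,
\[
\gamma_{n,J}(\zeta)\leq\min\left\{2,\ k^2(16^J/n)^{1/8}+2|U\setminus E_k(\zeta)|^{1/2}\right\}.
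\]
\end{proposition}

\begin{proof}
See Appendix \ref{app:chain}.
\end{proof}

\section{Correction of the Bias}\label{sec:corr}

Let $n$ be even, and let $\bar\T_n$ be the average of the two empirical costs computed from the two halves of the sample. Define
\[
\hat B_n=\frac{n^{2/d}(\bar\T_n-\T_n)}{2^{2/d}-1},\qquad \hat\T_n=\T_n-n^{-2/d}\hat B_n.
\]
Let $\hat f_n\in\mathcal{F}$ be a measurable maximizer of the dual problem at $P_n$, and let $\hat s_n^2=\Var_{P_n}\hat f_n$.

\begin{theorem}\label{thm:corr}
Let the conditions of Theorem \ref{thm:main} hold.
\begin{enumerate}
\item If $d\geq5$, then $\hat B_n\to B$ in $L^1$ and $E|\hat\T_n-\T(P,Q)|=o(n^{-2/d})$.
\item If $d=4$ and the potential is unique, then $\hat B_n\to B$ in $L^1$, $\hat s_n^2\to\Var_Pf_0$ almost surely, and
\[
\sqrt n\,\{\hat\T_n-\T(P,Q)\}\Rightarrow N(0,\Var_Pf_0).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
See Appendix \ref{app:rest}.
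\end{proof}

\textbf{Implications of the Theorem.} In case 2, if $\Var_Pf_0>0$, the Wald interval centered at $\hat\T_n$ with standard error $\hat s_n/\sqrt n$ has the nominal asymptotic coverage. The correction does not increase the asymptotic variance. In case 1, the corrected estimator converges faster than $\T_n$ at every pair with $B>0$. This includes all pairs in Example \ref{ex:dens}.

\newpage
\appendix
\begin{center}{\Huge Appendix}\end{center}

\section{On the Identified Set and the Bias Term}

The next lemma supplies the coordinates used in the rest of the proof.

\begin{lemma}\label{lem:lift}
There exist a probability $\zeta$ with compact support $\Z\subset U$, continuous maps $x(\cdot)$ and $y(\cdot)$ on $\Z$ that push $\zeta$ to $P$ and $Q$, and a bounded measurable field $(A_z)_{z\in U}$ of positive semidefinite matrices with the following properties. For each $f\in\cS$, put
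\[
c_f(z,z')=c(x(z),y(z'))-f(x(z))-f^c(y(z')),\qquad z,z'\in\Z.
\]
\begin{enumerate}
\item[(1)] $0\leq c_f(z,z')\leq C|z-z'|^2$.
\item[(2)] For each $\epsilon>0$ there is $C_\epsilon$ such that $c_f(z,z'')\leq c_f(z,z')+\epsilon|z-z'|^2+C_\epsilon|z'-z''|^2$.
\item[(3)] For a.e.\ $z_0\in\Z$, as $r\to0$,
\[
\sup\left\{|c_f(z,z')-A_{z_0}[z-z']| : z,z'\in\Z,\ |z-z_0|<r,\ |z'-z_0|<r\right\}=o(r^2).
\]
\item[(4)] For a.e.\ $z_0\in\Z$ with $\det A_{z_0}>0$, both $c_f(z_0,z)$ and $c_f(z,z_0)$ are positive for all $z\neq z_0$.
\item[(5)] With $\rho$ the density of $\zeta$, the quantity (\ref{eq:B}) equals $\kappa_d\int_U\rho(z)^{1-2/d}(\det A_z)^{1/d}dz$.
\end{enumerate}
\end{lemma}

\begin{proof}
All five properties are preserved by translations and dilations of $z$, with $A$ rescaled accordingly. We may therefore ignore the requirement $\Z\subset U$.

\medskip

\textsc{Step 1.} Choose $\Lambda$ so that the Hessian of $c$ has operator norm at most $\Lambda-1$ on $\mathbb{K}^2$. Fix $f\in\cS$. Let $u=\frac\Lambda2|\cdot|^2-f$ on $\mathbb{K}$ and $u=+\infty$ elsewhere. This function is a maximum of $1$-strongly convex functions. Hence its Legendre transform $v$ is differentiable on $\mathbb{R}^d$, the map $a=\nabla v$ is $1$-Lipschitz, and $a^{-1}(x)=\partial u(x)$.

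Call $(x,y)\in\mathbb{X}\times\mathbb{Y}$ \emph{tight} if $f(x)+f^c(y)=c(x,y)$, and put $\Phi(x,y)=\Lambda x-\nabla_xc(x,y)$. For a tight pair, the convex function $\frac\Lambda2|\cdot|^2-c(\cdot,y)+f^c(y)$ lies below $u$ on $\mathbb{K}$ and touches it at $x$. Therefore
\begin{align}\label{eq:tight}
a(\Phi(x,y))=x\qquad\text{for every tight pair.}
\end{align}

Fix an optimal plan $\pi$, the same for all $f$. Every pair in its support is tight. By (\ref{eq:tight}) and Assumption \ref{ass:c}, $\Phi$ is injective on this support, and so is a homeomorphism onto a compact set $\Z$. Let $z\mapsto(x(z),y(z))$ be its inverse, and let $\zeta$ be the image of $\pi$. These objects do not depend on $f$, and $x(\cdot)=a$ on $\Z$. Below, $x',y',x_0,\dots$ stand for $x(z'),y(z'),x(z_0),\dots$.

\medskip

\textsc{Step 2.} We prove (1) and (3). Clearly $c_f\geq0$. Since $(x',y')$ is tight, $c_f(z,z')=c(x,y')-c(x',y')-f(x)+f(x')$. Using $u(x)+v(z)=x\cdot z$ and the same identity at $z'$, we obtain
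\begin{align}\label{eq:cf}
c_f(z,z')={}&\{v(z')-v(z)-a(z)\cdot(z'-z)\}\notag\\
&+\{c(x,y')-c(x',y')-\nabla_xc(x',y')\cdot(x-x')-\tfrac\Lambda2|x-x'|^2\}.
\end{align}
The first bracket is at most $|z-z'|^2/2$ and the second is non-positive. This gives (1).

At a.e.\ $z_0$ the map $a$ has a derivative $M=M(z_0)$, which is symmetric with eigenvalues in $[0,1]$. For $z,z'\in\Z$ within distance $r$ of such a point $z_0\in\Z$, the first bracket in (\ref{eq:cf}) is $\frac12M[z-z']+o(r^2)$. Also $x-x'=M(z-z')+o(r)$. Since $\nabla^2_{xx}c$ and $y(\cdot)$ are continuous, (3) holds with
\begin{align}\label{eq:A}
A_{z_0}=\tfrac12\left\{M-M(\Lambda I-\nabla^2_{xx}c(x_0,y_0))M\right\}.
\end{align}
This matrix is positive semidefinite at density points of $\Z$, because $c_f\geq0$. Lipschitz maps that agree on $\Z$ have the same derivative a.e.\ on $\Z$, so up to a null set $A$ does not depend on $f$. We put $A_z=0$ off $\Z$ and on the exceptional null set.

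\medskip

\textsc{Step 3.} We prove (2). Tightness of $(x',y')$ gives
\[
c_f(z,z'')-c_f(z,z')-c_f(z',z'')=c(x,y'')-c(x,y')-c(x',y'')+c(x',y').
\]
Apply Taylor's formula to $c(\cdot,y'')-c(\cdot,y')$ at $x'$. The right-hand side is at most
\[
|\nabla_xc(x',y'')-\nabla_xc(x',y')|\,|z-z'|+\omega(|z'-z''|)\,|z-z'|^2,
\]
where $\omega$ is bounded and $\omega(s)\to0$ as $s\to0$. Both $x(z)$ and $\nabla_xc(x(z),y(z))=\Lambda x(z)-z$ are Lipschitz in $z$. So the first term is at most $C|z'-z''||z-z'|$, to which we apply Young's inequality. The second term is at most $\frac\epsilon2|z-z'|^2$ when $|z'-z''|$ is small, and at most $C_\epsilon|z'-z''|^2$ otherwise. Bounding $c_f(z',z'')$ by (1) gives (2).

\medskip

\textsc{Step 4.} We prove (4). Let $G_0$ be the set of $z_0\in\Z$ at which $M$ exists and is invertible. Such a point is isolated in the convex set $a^{-1}(x_0)$, so
\begin{align}\label{eq:fibre}
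a^{-1}(a(z_0))=\{z_0\},\qquad z_0\in G_0.
\end{align}
Let $G\subset G_0$ be the set where the matrix (\ref{eq:A}) is positive definite, and take $z_0\in G$. By (\ref{eq:tight}), (\ref{eq:fibre}) and Assumption \ref{ass:c}, the only tight pair with first coordinate $x_0$ is $(x_0,y_0)$.

Next,
\[
c_f(z,z_0)+c_f(z_0,z)=c(x,y_0)+c(x_0,y)-c(x,y)-c(x_0,y_0)\leq\Lambda|z-z_0||y-y_0|.
\]
By (3) there is then an integer $j=j(z_0)$ such that $|y-y_0|\geq|z-z_0|/j$ whenever $z\in\Z$ and $|z-z_0|\leq1/j$. Thus $G$ is a countable union of sets on which $y(\cdot)$ has a Lipschitz inverse. Consequently
\begin{align}\label{eq:null}
\{z\in G:y(z)\in N\}\text{ is null whenever $N$ is null.}
\end{align}
In particular, the Lipschitz function $f^c$ is differentiable at $y_0$ for a.e.\ $z_0\in G$. A tight pair $(x,y_0)$ then satisfies $\nabla_yc(x,y_0)=\nabla f^c(y_0)$. Hence the only tight pair with second coordinate $y_0$ is $(x_0,y_0)$.

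If $c_f(z_0,z)=0$, then $(x_0,y)$ is tight, so $y=y_0$. Since $(x,y)$ is tight, it follows that $x=x_0$, and thus $z=z_0$. The case $c_f(z,z_0)=0$ is symmetric.

\medskip

\textsc{Step 5.} We prove (5). We have $a(\Z)=\mathbb{X}$, and $a(\Z\setminus G_0)$ is null by the area formula. For Borel $E\subset G_0$, (\ref{eq:fibre}) and the area formula give $\zeta(E)=P(a(E))$ and $|a(E)|=\int_E\det M$. So $a$ is injective on $G_0$ and preserves null sets in both directions. It therefore matches the absolutely continuous parts of the two measures, and $\rho=(p\circ a)\det M$ a.e.\ on $G_0$.

For a.e.\ $z\in G_0$, the function $u$ is twice differentiable at $a(z)$. Differentiating the relation $z\in\partial u(a(z))$ gives $M^{-1}=\Lambda I-\nabla^2f(a(z))$. By (\ref{eq:A}), $A_z=\frac12MH(a(z))M$. Hence
\[
\rho^{1-2/d}(\det A)^{1/d}=\tfrac12\left\{\left(p^{1-2/d}(\det H)^{1/d}\right)\circ a\right\}\det M\qquad\text{a.e.\ on }G_0.
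\]
Since $\det A=0$ a.e.\ off $G_0$, a change of variables gives (5).
\end{proof}

Our theorems concern only the law of the sample. We may thus assume that $X_i=x(Z_i)$, where $Z_1,Z_2,\dots$ are i.i.d.\ with law $\zeta$ and have empirical distribution $\zeta_n$. By the gluing lemma, every coupling of $(P_n,Q)$ is the image of a coupling of $(\zeta_n,\zeta)$. Therefore
\begin{align}\label{eq:decomp}
\T_n-\T(P,Q)=(P_n-P)f+\T_{c_f}(\zeta_n,\zeta)\qquad\text{for every }f\in\cS.
\end{align}

\begin{lemma}\label{lem:cons}
There are uniformly bounded random variables $\delta_n\to0$ a.s.\ such that every maximizer of the dual problem at $P_n$ is within uniform distance $\delta_n$ of $\cS$.
\end{lemma}

\begin{proof}
Let $\delta(s)$ be the largest distance to $\cS$ of an $f\in\mathcal{F}$ with $Pf+Qf^c\geq\T(P,Q)-2s$. This function is bounded and non-decreasing. By compactness of $\mathcal{F}$, it tends to zero as $s\to0$. Take $\delta_n=\delta(\sup_{f\in\mathcal{F}}|(P_n-P)f|)$. The supremum tends to zero a.s., again by compactness.
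\end{proof}

\section{Proofs of Results in Section \ref{sec:main}}

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}

The proof rests on two propositions, which are established in Appendix \ref{app:props}.

\begin{proposition}\label{pro:low}
Let $d\geq4$ and $f\in\cS$. Then $E[(B-n^{2/d}\T_{c_f}(\zeta_n,\zeta))_+]\to0$.
\end{proposition}

\begin{proposition}\label{pro:up}
Let $\Theta_K=\limsup_nn^{2/d}E[\T_{c_{f_0}}(\zeta_n,\zeta_n^K)]$. If $d\geq5$, then $\Theta_0\leq B$. If $d=4$, then $\Theta_0<\infty$ and $\limsup_{K\to\infty}\Theta_K\leq B$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textsc{Step 1.} Let $d\geq5$. The two propositions and the identity $|s|=s+2s_-$ show that $n^{2/d}\T_{c_{f_0}}(\zeta_n,\zeta)\to B$ in $L^1$. Since $E|(P_n-P)f_0|=O(n^{-1/2})$, part 1 follows from (\ref{eq:decomp}).

\medskip

\textsc{Step 2.} From now on $d=4$. Put $Y_n=\sqrt n\{\T_n-\T(P,Q)\}$, $\G_n=\sqrt n(P_n-P)$ and $\Gamma_k=E[\max_{i\leq k}\G f_i]$. By (\ref{eq:decomp}), $Y_n\geq\max_{i\leq k}\G_nf_i$ and
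\[
E[Y_n]=\sqrt n\,E[\T_{c_{f_0}}(\zeta_n,\zeta)].
\]
The central limit theorem and boundedness in $L^2$ give $E[\max_{i\leq k}\G_nf_i]\to\Gamma_k$. Hence $\Gamma_k\leq\Theta_0$ for all $k$. By monotone convergence $V$ is integrable and $\Gamma_k\uparrow E[V]$.

\medskip

\textsc{Step 3.} We show that $\limsup_nE[Y_n]\leq B+E[V]$. Let $\hat f$ be a dual maximizer at $P_n$. Put $\phi=(\hat f-f_0)\circ x$ and $\psi=(f_0^c-\hat f^c)\circ y$. Then $\phi(z)-\psi(z')\leq c_{f_0}(z,z')$. By (\ref{eq:decomp}), for any $K$,
\[
\T_{c_{f_0}}(\zeta_n,\zeta)=\zeta_n\phi-\zeta\psi\leq\T_{c_{f_0}}(\zeta_n,\zeta_n^K)+(\zeta_n^K-\zeta)\psi.
\]
For $f\in\cS$ we have $(f_0^c-f^c)\circ y=(f-f_0)\circ x$, because $c_f$ and $c_{f_0}$ vanish on the diagonal. The map $f\mapsto f^c$ is $1$-Lipschitz in the uniform norm. Lemma \ref{lem:cons} therefore gives
\[
(\zeta_n^K-\zeta)\psi\leq\sup_i\,(\zeta_n^K-\zeta)\{(f_i-f_0)\circ x\}+\delta_n\|\zeta_n^K-\zeta\|.
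\]

The vector $(\sqrt n(\zeta_n-\zeta)(R))_{R\in\D_K}$ is bounded in $L^2$ and asymptotically Gaussian. Hence the last term has expectation $o(n^{-1/2})$. The supremum, multiplied by $\sqrt n$, is a fixed Lipschitz function of this vector, so its expectation converges.

To identify the limit, realize $\G f$ as $\tilde\G(f\circ x)$, where $\tilde\G$ is the centered Gaussian process on $L^2(\zeta)$ with covariance $\operatorname{Cov}_\zeta$. Let $\mathbb{E}_K$ denote conditional expectation under $\zeta$ given $\D_K$. The term with $f_0$ has mean zero, so the limit is $E[\sup_i\tilde\G(\mathbb{E}_K[f_i\circ x])]$. Now $\tilde\G(\mathbb{E}_Kh)$ is the conditional expectation of $\tilde\G h$ given $(\tilde\G1_R)_{R\in\D_K}$. By Jensen's inequality the limit is at most $E[V]$. Thus $\limsup_nE[Y_n]\leq\Theta_K+E[V]$, and we let $K\to\infty$.

\medskip

\textsc{Step 4.} Put $Y_{n,k}=Y_n-B-\max_{i\leq k}\G_nf_i$. By (\ref{eq:decomp}),
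\[
Y_{n,k}=\min_{i\leq k}\{\sqrt n\,\T_{c_{f_i}}(\zeta_n,\zeta)-B\}.
\]
So $E[(Y_{n,k})_-]\to0$ by Proposition \ref{pro:low}. Together with Step 3, this yields
\[
\limsup_nE|Y_{n,k}|\leq E[V]-\Gamma_k.
\]
The right-hand side tends to zero as $k\to\infty$. Moreover $\max_{i\leq k}\G_nf_i\Rightarrow\max_{i\leq k}\G f_i$ with convergence of means, and the latter variable tends to $V$ in $L^1$. This proves part 2. If the potential is unique, then $E[V]=\Gamma_0=0$, and the last display with $k=0$ is part 3.
\end{proof}

\subsection{Proofs of Propositions \ref{pro:low} and \ref{pro:up}}\label{app:props}

We first recall the dyadic bound of \cite{DSS,FG}, in the form given by \cite{WB}, Proposition 1. For probabilities $\alpha,\beta$ on $U$,
\begin{align}\label{eq:dyadic}
W_2^2(\alpha,\beta)\leq C\sum_{j\geq1}4^{-j}\sum_{R\in\D_j}|\alpha(R)-\beta(R)|.
\end{align}
For any probability $\xi$ on $U$ and its empirical distribution $\xi_N$, the inner sum has mean at most $\min\{2,2^{jd/2}N^{-1/2}\}\leq2^{j+1}N^{-1/d}$. This gives the crude bound
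\begin{align}\label{eq:crude}
E[W_2^2(\xi_N,\xi)]\leq CN^{-1/d}.
\end{align}

Next let $\Omega$ be a bounded convex set, let $A$ be positive definite, and put $b_{A,\Omega}(z)=\inf_{z'\notin\Omega}A[z-z']$. For finite measures $\alpha,\beta$, restricted to $\Omega$, the \emph{boundary cost} is
\[
\T^b_{A,\Omega}(\alpha,\beta)=\inf_\pi\left\{\int A[z-z']\,d\pi+(\alpha-\pi_1)b_{A,\Omega}+(\beta-\pi_2)b_{A,\Omega}\right\}.
\]
The infimum is over measures $\pi$ on $\Omega^2$ with marginals $\pi_1\leq\alpha$ and $\pi_2\leq\beta$. The square root of $\T^b_{I,\Omega}$ satisfies the triangle inequality \cite{FiGi}. If $\Omega,\Omega'$ are disjoint, $z\in\Omega$ and $z'\in\Omega'$, then splitting the segment $[z,z']$ where it leaves $\Omega$ shows that
\begin{align}\label{eq:segment}
A[z-z']\geq b_{A,\Omega}(z)+b_{A,\Omega'}(z').
\end{align}
We use the following known result.

\begin{theorem}[\cite{HGT}, Theorems 1.1 and 1.2]\label{thm:HGT}
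For $d\geq3$ there is $\kappa_d\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] If $\xi$ is the uniform law on a bounded convex domain $\Omega$, then $N^{2/d}E[W_2^2(\xi_N,\xi)]\to\kappa_d|\Omega|^{2/d}$.
\item[(b)] Let $\Pi$ be a Poisson process of unit intensity, $\Omega_L=(0,L)^d$ and $\tau=L^{-d}\Pi(\Omega_L)$. Then $L^{-d}E[\T^b_{I,\Omega_L}(\Pi,\tau\lambda)]\to\kappa_d$ as $L\to\infty$.
\end{enumerate}
\end{theorem}

Let $\Pi_s$ be a Poisson process of intensity $s$ on $U$. Put
\[
\Psi(s,A)=E[\T_A(\Pi_s,\Pi_s(U)\lambda|_U)],\qquad\Psi^b(s,A)=E[\T^b_{A,U}(\Pi_s,s\lambda)].
\]

\begin{lemma}\label{lem:cell}
Let $A$ be positive definite. Then $\Psi(s,A)\leq C\|A\|s^{1-2/d}$ for all $s$, and
\[
\limsup_{s\to\infty}s^{2/d-1}\Psi(s,A)\leq\kappa_d(\det A)^{1/d}\leq\liminf_{s\to\infty}s^{2/d-1}\Psi^b(s,A).
\]
\end{lemma}

\begin{proof}
For the claims on $\Psi$, condition on $\Pi_s(U)$. Then apply Theorem \ref{thm:HGT}(a), with $\Omega=U$ and $\Omega=A^{1/2}U$ respectively, and Jensen's inequality.

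For $\Psi^b$, we first remove $\tau$ from part (b). Move $\tau\lambda$ by the dilation of ratio $\tau^{1/d}$ about the center of $\Omega_L$, keeping the pairs with both ends in $\Omega_L$. Each displacement is at most $CL|\tau-1|$, and so is the distance of any unmatched point to the boundary. Hence
\[
\T^b_{I,\Omega_L}(\tau\lambda,\lambda)\leq C(1+\tau)(\tau-1)^2L^{d+2}.
\]
The mean of this bound is $O(L^2)=o(L^d)$. By the triangle inequality, $L^{-d}E[\T^b_{I,\Omega_L}(\Pi,\lambda)]\to\kappa_d$.

The linear map $s^{1/d}(\det A)^{-1/(2d)}A^{1/2}$ sends $U$ to a parallelepiped $\Omega$ of volume $s$, and
\[
\Psi^b(s,A)=s^{-2/d}(\det A)^{1/d}E[\T^b_{I,\Omega}(\Pi,\lambda)].
\]
For fixed $L$ and $s\to\infty$, the set $\Omega$ contains $(1-o(1))sL^{-d}$ disjoint translates $R$ of $\Omega_L$. Restrict any admissible $\pi$ to the sets $R\times R$. By (\ref{eq:segment}) and $b_{I,\Omega}\geq b_{I,R}$, we get $\T^b_{I,\Omega}\geq\sum_R\T^b_{I,R}$. Take expectations, and let $s\to\infty$ and then $L\to\infty$.
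\end{proof}

\textbf{Local Poisson approximation.} Both propositions use the following construction. Fix $m\geq1$. For $n\geq m$, let $J=J(n)$ be the integer for which $m_n\equiv n2^{-dJ}\in[m,2^dm)$, and put $\ell=2^{-J}$. Note that $n^{2/d}\ell^2=m_n^{2/d}$. For $z\in U$, let $R_n(z)\in\D_J$ be the cube containing $z$. Let $\alpha_{n,z}$ and $\beta_{n,z}$ be the images of the restrictions of $n\zeta_n$ and $n\zeta$ to $R_n(z)$ under the dilation that maps this cube onto $U$.

Consider a subsequence along which $m_n\to m'$. By Lebesgue's differentiation theorem, for a.e.\ $z$,
\[
\|\beta_{n,z}-m'\rho(z)\lambda|_U\|\to0.
\]
The binomial process $\alpha_{n,z}$ has mean measure $\beta_{n,z}$. It can be coupled with a Poisson process of the same mean so that they differ with probability at most $n\zeta(R_n(z))^2\to0$. Thus, for a.e.\ $z$, it can be coupled with $\Pi_{m'\rho(z)}$ so that they agree with probability tending to one. Its total mass is bounded in $L^2$.

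These facts allow us to pass to the limit in expected costs, because of the following bounds on $U$. Both $\T_A(\alpha,\beta)$ and $\T^b_{A,U}(\alpha,\beta)$ are at most $C\|A\|(\|\alpha\|+\|\beta\|)$. They change by at most $C\|A-A'\|(\|\alpha\|+\|\beta\|)$ when $A$ is replaced by $A'$. They change by at most $C\|A\|(\|\alpha-\alpha'\|+\|\beta-\beta'\|)$ when the measures are replaced by $\alpha',\beta'$. For the last bound, reduce a plan until it fits under the new marginals and treat the remaining mass arbitrarily.

\begin{proof}[Proof of Proposition \ref{pro:low}]
We may assume $B>0$.

\medskip

\textsc{Step 1.} Fix $\eta>0$. By Lemma \ref{lem:lift}(5) and the theorems of Lusin and Egorov, there is a compact set $E\subset\Z$ with the following properties:
\begin{itemize}
\item $A$ is continuous and positive definite on $E$;
\item Lemma \ref{lem:lift}(3) holds uniformly over $z_0\in E$, and Lemma \ref{lem:lift}(4) holds at every $z_0\in E$;
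\item $\kappa_d\int_E\rho^{1-2/d}(\det A)^{1/d}\geq B-\eta$.
\end{itemize}
Let $\mathcal{G}_n$ be the set of cubes of $\D_J$ that meet $E$. For each of them pick $z_R\in R\cap E$ and put $A_R=A_{z_R}$. Let $b=\sum_{R\in\mathcal{G}_n}b_{A_R,R}1_R$, so that $0\leq b\leq C\ell^2$.

We claim that there are constants $\epsilon_n\to0$ such that, for all $z,z'\in\Z$,
\begin{align}\label{eq:minor}
c_f(z,z')+\epsilon_n\ell^2\geq
\begin{cases}
A_R[z-z']&\text{if $z,z'$ lie in the same }R\in\mathcal{G}_n,\\
b(z)+b(z')&\text{otherwise.}
\end{cases}
\end{align}
The first case is the uniform version of Lemma \ref{lem:lift}(3).

Suppose the second case fails. Then, along a subsequence, there are pairs $z,z'$ of that type with $c_f(z,z')+\epsilon\ell^2<b(z)+b(z')$, for a fixed $\epsilon>0$. One of the two points lies in some $R\in\mathcal{G}_n$, and $c_f(z,z')=O(\ell^2)$. Every limit point of these pairs is thus a zero of $c_f$ with one coordinate in $E$. By Lemma \ref{lem:lift}(4), $|z-z'|\to0$. Expanding at $z_R$,
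\[
c_f(z,z')=A_R[z-z']+o(|z-z'|^2+\ell^2).
\]
The matrices $A_R$ are uniformly positive definite, so $|z-z'|=O(\ell)$ and the remainder is $o(\ell^2)$. If the other point lies in some $R'\in\mathcal{G}_n$, then $A_{R'}=A_R+o(1)$, and (\ref{eq:segment}) gives $A_R[z-z']\geq b(z)+b(z')-o(\ell^2)$. If it does not, the same inequality follows from the definition of $b$. Either way we reach a contradiction.

\medskip

\textsc{Step 2.} Integrate (\ref{eq:minor}) against an optimal plan, and restrict that plan to the sets $R\times R$. This gives
\[
n^{2/d}\T_{c_f}(\zeta_n,\zeta)+\epsilon_nm_n^{2/d}\geq\Sigma_n\equiv n^{2/d}\sum_{R\in\mathcal{G}_n}\T^b_{A_R,R}(\zeta_n,\zeta).
\]
Changing one observation changes $\Sigma_n$ by at most $Cm_n^{2/d}/n$. By the Efron--Stein inequality, $\Var\Sigma_n\to0$. Rescaling each cube,
\[
E[\Sigma_n]\geq m_n^{2/d-1}\int_EE\left[\T^b_{A_{R_n(z)},U}(\alpha_{n,z},\beta_{n,z})\right]dz.
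\]
Along a subsequence with $m_n\to m'$, the integrand tends to $\Psi^b(m'\rho(z),A_z)$ for a.e.\ $z\in E$. By Fatou's lemma,
\[
\liminf_nE[\Sigma_n]\geq\inf_{m'\geq m}\int_E(m')^{2/d-1}\Psi^b(m'\rho(z),A_z)\,dz.
\]
By Lemma \ref{lem:cell} and Fatou's lemma again, the right-hand side is at least $B-2\eta$ for large $m$. The expectation in the proposition therefore has upper limit at most $2\eta$, and $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:up}]
Fix $\epsilon\in(0,1)$ and let $g(z,z')=c_{f_0}(z,z')+\epsilon|z-z'|^2$. By Lemma \ref{lem:lift}(2) and the gluing lemma,
\begin{align}\label{eq:split}
\T_{c_{f_0}}(\zeta_n,\zeta_n^K)\leq\T_g(\zeta_n,\zeta_n^J)+C_\epsilon W_2^2(\zeta_n^J,\zeta_n^K).
\end{align}

\textsc{Step 1.} The measures $\zeta_n$ and $\zeta_n^J$ give the same mass to each cube of $\D_J$. Transporting within cubes,
\[
n^{2/d}E[\T_g(\zeta_n,\zeta_n^J)]\leq m_n^{2/d-1}\int_Ue_n(z)\,dz,
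\]
where $e_n(z)=\ell^{-2}E[\T_g(n\zeta_n|_R,n\zeta_n^J|_R)]$ with $R=R_n(z)$. Conditioning on the number of observations in $R$ and using (\ref{eq:crude}), we find $e_n(z)\leq C\{m_n\theta(R_n(z))\}^{1-1/d}$. So $(e_n)$ is bounded in $L^{d/(d-1)}(U)$, and hence uniformly integrable.

Consider a subsequence with $m_n\to m'$. For a.e.\ $z$ with $\rho(z)=0$, the last bound gives $e_n(z)\to0$. For a.e.\ $z$ with $\rho(z)>0$, Lemma \ref{lem:lift}(3) allows us to replace the rescaled cost by $A_z+\epsilon I$, with an error $o(1)$ per unit of mass. Also $\beta_{n,z}/\beta_{n,z}(U)\to\lambda|_U$ in total variation. In both cases $e_n(z)\to\Psi(m'\rho(z),A_z+\epsilon I)$. Therefore
\[
\limsup_nn^{2/d}E[\T_g(\zeta_n,\zeta_n^J)]\leq\sup_{m'\geq m}\int_U(m')^{2/d-1}\Psi(m'\rho(z),A_z+\epsilon I)\,dz.
\]
By Lemma \ref{lem:cell} the integrand is at most $C\rho^{1-2/d}$. By the same lemma and the reverse Fatou lemma, the limit of the right-hand side as $m\to\infty$ is at most
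\[
B_\epsilon\equiv\kappa_d\int_U\rho^{1-2/d}\det(A+\epsilon I)^{1/d}.
\]
Lemma \ref{lem:lift}(5) shows that $B_\epsilon\to B$ as $\epsilon\to0$.

\medskip

\textsc{Step 2.} Let $d\geq5$ and $K=0$. For the pair $(\zeta_n^J,\zeta)$, the inner sum in (\ref{eq:dyadic}) is the same for all $j\geq J$. Hence
\[
n^{2/d}E[W_2^2(\zeta_n^J,\zeta)]\leq Cn^{2/d-1/2}\sum_{j\geq1}4^{-j}2^{d\min\{j,J\}/2}\leq Cm^{2/d-1/2}.
\]
Letting $n\to\infty$, $m\to\infty$ and $\epsilon\to0$ in (\ref{eq:split}), in this order, gives $\Theta_0\leq B$.

\medskip

\textsc{Step 3.} Let $d=4$ and fix $K\geq0$. For $R\in\D_K$ with $\zeta(R)>0$, let $\zeta_R$ be the image of $\zeta(\cdot\mid R)$ under the dilation onto $U$, and let $N_R=n\zeta_n(R)$. Once $J\geq K$, we can transport within each such $R$. Given $N_R$, the observations in $R$ are i.i.d., so Theorem \ref{thm:chain} yields
\[
\sqrt n\,E[W_2^2(\zeta_n^J,\zeta_n^K)]\leq C\sum_R|R|^{1/2}E\left[\sqrt{N_R/n}\,\{\gamma_{N_R,J-K}(\zeta_R)+N_R^{-1}\}\right].
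\]
Terms with $N_R=0$ are read as zero. Almost surely $N_R/n\to\zeta(R)$, and hence $\limsup_n16^{J-K}/N_R\leq1/(m\theta(R))$. By Proposition \ref{pro:gamma} and the reverse Fatou lemma, the upper limit of the last display is, for every $k$, at most
\[
C\sum_R\sqrt{|R|\zeta(R)}\left\{k^2(m\theta(R))^{-1/8}+|U\setminus E_k(\zeta_R)|^{1/2}\right\}.
\]
Let $m\to\infty$ and then $k\to\infty$. Combined with Step 1 and (\ref{eq:split}), this gives
\[
\Theta_K\leq B_\epsilon+CC_\epsilon\eta_K,\qquad\eta_K\equiv\sum_{R\in\D_K}\sqrt{\zeta(R)\,|R\cap\{\rho=0\}|}.
\]
In particular $\Theta_0<\infty$.

Finally, $\eta_K$ is the integral of the function equal to $\{\theta(R)|R\cap\{\rho=0\}|/|R|\}^{1/2}$ on each $R\in\D_K$. These functions are bounded in $L^2(U)$ and converge a.e.\ to $(\rho1_{\{\rho=0\}})^{1/2}=0$. So $\eta_K\to0$. Letting $K\to\infty$ and then $\epsilon\to0$ completes the proof.
\end{proof}

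\subsection{Proofs of Theorem \ref{thm:chain} and Proposition \ref{pro:gamma}}\label{app:chain}

In this subsection $d=4$, all cubes are dyadic, and $\zeta$ is an arbitrary probability on $U$. Given another probability $\nu$ on $U$, put
\[
D(R)=\sum_{R'\text{ child of }R}|\nu(R')-\zeta(R')|,\qquad F(S)=\sum_{R\supsetneq S}D(R)\left(\frac{\ell(S)}{\ell(R)}\right)^3.
\]
The next lemma is the chaining argument. It is deterministic.

\begin{lemma}\label{lem:path}
Let $\cL$ be a finite partition of $U$ into cubes, and let $\cI$ be the set of cubes that strictly contain an element of $\cL$. Then
\[
W_2^2(\nu,\zeta)\leq C\sum_{S\in\cL}\ell(S)^2\{F(S)+\zeta(S)\}+\sum_{R\in\cI}\ell(R)^2\{CF(R)-\zeta(R)\}_+.
\]
\end{lemma}

\begin{proof}
Since $W_2^2\leq4$, we may assume $\cL\neq\{U\}$. By duality it suffices to bound $\nu\phi-\zeta\psi$, where $\phi,\psi$ are bounded Borel functions with $\phi(z)-\psi(z')\leq|z-z'|^2$.

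\medskip

\textsc{Step 1.} We stop the chain. Put $\overline\phi_R=\sup_R\phi$ and $\underline\psi_R=\inf_R\psi$, so that
\begin{align}\label{eq:bracket}
\overline\phi_R-\underline\psi_{R'}\leq\operatorname{diam}(R\cup R')^2.
\end{align}
Let $\cP$ consist of the maximal cubes $S$ that belong to $\cL$ or satisfy $\underline\psi_S-\overline\phi_S\geq\ell(S)^2$. It is a partition of $U$, and $\cP\subset\cL\cup\cI$. If $\cP=\{U\}$, then $\nu\phi-\zeta\psi<0$ and we are done. Otherwise each $S\in\cP$ has a parent $\hat S$, and maximality gives $\underline\psi_{\hat S}-\overline\phi_{\hat S}<4\ell(S)^2$.

Let $h$ be the function whose value on $S\in\cP$ is
\[
h_S=\max\{\overline\phi_S,\ \underline\psi_{\hat S}-4\ell(S)^2\}.
\]
Then $h\geq\phi$, and
\begin{align}\label{eq:h}
\underline\psi_{\hat S}-4\ell(S)^2\leq h_S\leq\overline\phi_{\hat S}.
\end{align}
Moreover $h_S-\underline\psi_S\leq\max\{\overline\phi_S-\underline\psi_S,-4\ell(S)^2\}$. This is at most $4\ell(S)^2$ in all cases, and at most $-\ell(S)^2$ if $S\in\cI$. Consequently
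\begin{align}\label{eq:offset}
\nu\phi-\zeta\psi\leq(\nu-\zeta)h+4\sum_{S\in\cP\cap\cL}\ell(S)^2\zeta(S)-\sum_{S\in\cP\cap\cI}\ell(S)^2\zeta(S).
\end{align}

\textsc{Step 2.} We bound the links. If the closures of $S,S'\in\cP$ meet, then (\ref{eq:bracket}) and (\ref{eq:h}) give
\[
|h_S-h_{S'}|\leq36\{\ell(S)^2+\ell(S')^2\}.
\]
Let $R$ strictly contain a cube of $\cP$. The total variation of $h$ in the interior of $R$ is the sum of these jumps, weighted by the areas of the common faces. The boundary of $S$ has area $8\ell(S)^3$, so this total variation is at most $C\sum_{S\in\cP,\,S\subset R}\ell(S)^5$.

Write $h_R$ for the Lebesgue average of $h$ on $R$. The $L^1$ Poincar\'e inequality bounds $\int_R|h-h_R|$ by $C\ell(R)$ times the total variation. Hence, for each child $R'$ of $R$,
\[
|h_{R'}-h_R|\leq C\ell(R)^{-3}\sum_{S\in\cP,\,S\subset R}\ell(S)^5.
\]

\textsc{Step 3.} We sum the chain. We have $h=h_U+\sum_R\sum_{R'\text{ child of }R}(h_{R'}-h_R)1_{R'}$, where $R$ ranges over the cubes of Step 2. Since $\nu(U)=\zeta(U)$,
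\[
(\nu-\zeta)h\leq C\sum_RD(R)\ell(R)^{-3}\sum_{S\in\cP,\,S\subset R}\ell(S)^5=C\sum_{S\in\cP}\ell(S)^2F(S).
\]
Insert this in (\ref{eq:offset}), take positive parts in the sum over $\cP\cap\cI$, and extend the sums to all of $\cL$ and $\cI$. The resulting bound does not depend on $(\phi,\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
We apply Lemma \ref{lem:path} with $\nu=\zeta_n^J$ and the non-random partition $\cL$ of Definition \ref{def:gamma}.

\medskip

\textsc{Step 1.} If $R$ has level less than $J$, then $\|D(R)\|_{L^2}\leq\sum_{R'}\sqrt{\zeta(R')/n}\leq4\sqrt{\zeta(R)/n}$. Otherwise $D(R)=|\zeta_n(R^J)-\zeta(R^J)|\,\zeta(R)/\zeta(R^J)$. In both cases $\|D(R)\|_{L^2}\leq4\sigma(R)\ell(R)^2/\sqrt n$. Hence, for every cube $S$,
\begin{align}\label{eq:flux}
\|F(S)\|_{L^2}\leq\frac{4\ell(S)^2}{\sqrt n}\sum_{R\supsetneq S}\sigma(R)\frac{\ell(S)}{\ell(R)}\leq4t(S)\sum_{i\geq1}2^{-i/2}\leq10\,t(S).
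\end{align}
Each $S\in\cL$ satisfies $\zeta(S)\leq t(S)$ or has level $n$. Therefore
\[
E\sum_{S\in\cL}\ell(S)^2\{F(S)+\zeta(S)\}\leq11\,n^{-1/2}\gamma_{n,J}(\zeta)+4^{-n},
\]
and $4^{-n}\leq n^{-3/2}$.

\medskip

\textsc{Step 2.} Every $R\in\cI$ satisfies $\zeta(R)>t(R)$. Use $(s-s')_+\leq s^2/s'$ for $s'>0$, together with (\ref{eq:flux}). The second sum in Lemma \ref{lem:path} then has mean at most $C\sum_{R\in\cI}\chi(R)$, where
\[
\chi(R)=\frac{\ell(R)^2t(R)^2}{\zeta(R)}=\frac{w(R)^2\ell(R)^6}{n\,\zeta(R)}.
\]
For a child $R'$ of $R$ we have $w(R')^2\geq w(R)^2/2$. We distinguish two cases.

Suppose all sixteen children of $R$ belong to $\cI$. By the Cauchy--Schwarz inequality, $\sum_{R'}1/\zeta(R')\geq256/\zeta(R)$. Hence
\[
\sum_{R'}\chi(R')\geq\tfrac12\cdot\tfrac1{64}\cdot256\,\chi(R)=2\chi(R).
\]
Otherwise $R$ has a child $S\in\cL$, and
\[
\chi(R)\leq\ell(R)^2t(R)=n^{-1/2}w(R)|R|\leq16\sqrt2\,n^{-1/2}w(S)|S|.
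\]
Each cube has at most one parent, so summing over $R$ gives
\[
\sum_{R\in\cI}\chi(R)\leq\tfrac12\sum_{R\in\cI}\chi(R)+16\sqrt2\,n^{-1/2}\gamma_{n,J}(\zeta).
\]
The set $\cI$ is finite, so the sum is at most $32\sqrt2\,n^{-1/2}\gamma_{n,J}(\zeta)$. With Step 1, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:gamma}]
Let $S(z)$ be the cube of $\cL$ containing $z$, so that $\gamma_{n,J}(\zeta)=\int_Uw(S(z))\,dz$. Let $\theta^*(z)=\sup_{R\ni z}\theta(R)$. Then $w(S(z))\leq\sqrt{\theta^*(z)}$. The maximal cubes with $\theta(R)>s$ are disjoint, so $|\{\theta^*>s\}|\leq1/s$. Hence, for any Borel set $E\subset U$,
\begin{align}\label{eq:kolm}
\int_Ew(S(z))\,dz\leq\int_0^\infty\min\{|E|,s^{-2}\}\,ds=2|E|^{1/2}.
\end{align}
Taking $E=U$ gives the first bound.

Now let $z\in E_k(\zeta)$, and let $j$ be the level of $S=S(z)$. A cube $R\ni z$ of level $i$ satisfies
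\[
\sigma(R)\leq k^{3/2}4^{-(i-J)_+}\leq k^{3/2}2^{-(i-J)/2}.
\]
It follows that $w(S)\leq k^{3/2}2^{-(j-J)/2}$. If $j<n$, then $|S|/k\leq\zeta(S)\leq t(S)\leq\sqrt{k|S|/n}$, and so $16^j\geq n/k^3$. The last inequality also holds if $j=n$. Therefore
\[
w(S)\leq k^{3/2}(k^316^J/n)^{1/8}\leq k^2(16^J/n)^{1/8}.
\]
Integrate this over $E_k(\zeta)$, and use (\ref{eq:kolm}) on the complement.
\end{proof}

\section{Proofs of Results in Sections \ref{sec:ex} and \ref{sec:corr}}\label{app:rest}

\begin{proof}[Proofs for the examples]
In Example \ref{ex:dens}, write $f_0=|\cdot|^2-2\varphi$ with $\varphi$ convex. Then $T=\nabla\varphi$ and $H=2\nabla^2\varphi$. When both measures are absolutely continuous, the equation $p=(q\circ\nabla\varphi)\det\nabla^2\varphi$ holds $P$-a.s.\ (\cite{McCann}, Section 4). Substituting it in (\ref{eq:B}) gives (\ref{eq:Bquad}).

If $f\in\cS$ is differentiable at $x\in\mathbb{X}$, then $\nabla f(x)=\nabla_xc(x,y)$ for any $(x,y)$ in the support of an optimal plan. So two elements of $\cS$ have the same gradient a.e.\ on $\mathbb{X}$. If $\mathbb{X}$ is the closure of a connected open set, they differ by a constant on $\mathbb{X}$. This constant is zero, by the normalization $Pf=0$.

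In Example \ref{ex:two}, the restrictions to $\mathbb{X}$ of the elements of $\cS$ are the centered functions with $f(x)-f(x')\leq|x-x'|^2$ on $\mathbb{X}^2$. Such a function is constant on each cube, and its two values differ by at most $s^2$. The indicator of one cube has variance $1/4$, so $V$ has the law of $\frac12s^2|N(0,1)|$. By (\ref{eq:Bquad}), $B=\sqrt2\,\kappa_4$.

In Example \ref{ex:sing}, the claim is immediate from (\ref{eq:B}) if $P$ is singular. If $Q$ is carried by a null set $N$, then $\zeta$ is carried by $\{z:y(z)\in N\}$. By (\ref{eq:null}), $\rho=0$ a.e.\ on $\{\det A>0\}$. Hence $B=0$ by Lemma \ref{lem:lift}(5).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
In both cases, Theorem \ref{thm:main} gives
\[
\T_n=\T(P,Q)+(P_n-P)f_0+n^{-2/d}B+r_n,\qquad E|r_n|=o(n^{-2/d}).
\]
Apply this to each half of the sample and average. The two linear terms average to $(P_n-P)f_0$, so $\bar\T_n$ has the same expansion with $2^{2/d}B$ in place of $B$. Hence $\hat B_n\to B$ in $L^1$, and
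\[
E|\hat\T_n-\T(P,Q)-(P_n-P)f_0|=o(n^{-2/d}).
\]
If $d\geq5$, the linear term is itself $o(n^{-2/d})$ in $L^1$. If $d=4$, the central limit theorem applies to it. In that case Lemma \ref{lem:cons} and uniqueness of the potential show that $\hat f_n\to f_0$ uniformly on $\mathbb{X}$, almost surely. This gives $\hat s_n^2\to\Var_Pf_0$.
\end{proof}

\end{document}
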